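\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\def\g{\gamma}
\def\G{\Gamma}
\def\l{\lambda}
\def\L{\Lambda}
\def\s{\sigma}
\def\w{\omega}
\def\e{\epsilon}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\T{\mathcal{T}}
\def\A{\mathcal{A}}
\def\MF{\mathcal{MF}}
\def\PMF{\mathcal{PMF}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\Ub{\overline{U}}
\def\Ob{\overline{O}}
\DeclareMathOperator{\Sh}{Sh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title{Growth, Hausdorff dimension and spectrum for sublattices of Teichm\"uller lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a non-elementary subgroup of a mapping class group, let $\delta$ be the growth exponent of its orbits in Teichm\"uller space, and let $h$ be the dimension of Teichm\"uller space. Set $D=(\delta-h+2)/2$. We show that if $D>0$, then the conical limit set of $H$ has Hausdorff dimension exactly $h-2+D$ in the piecewise linear sphere of projective measured foliations. Furthermore, $D$ is the essential supremum of the dimensions in which this set meets the boundaries of Teichm\"uller discs. For every subgroup, the bottom of the spectrum of the Laplacian along Teichm\"uller discs, on the corresponding cover, is $D(1-D)$ if $D\ge 1/2$, and $1/4$ otherwise. These are analogues of the theorems of Bishop and Jones, and of Elstrodt, Patterson and Sullivan. We do not assume finite generation, convex cocompactness or Zariski density.

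Subject code: 37E30, 30F60, 28A80, 20F65.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\G$ be the mapping class group of an orientable surface $\Sigma$ of genus $g$ with $n$ punctures, and suppose that the dimension $h=6g-6+2n$ of the Teichm\"uller space $\T$ is at least four. An orbit $\G x\subset\T$ is called a \emph{Teichm\"uller lattice}. By work of Athreya, Bufetov, Eskin and Mirzakhani \cite{abem}, a ball of radius $r$ contains asymptotically a constant times $e^{hr}$ lattice points, and Maher \cite{maher} proved that almost all of these come from pseudo-Anosov elements. One step in Maher's argument is that a set of lattice points has density zero if its limit set has measure zero. In this paper we find an exact relation between the growth of a large subgroup $H<\G$ and the size of its limit set.

We write $d_\g=d_\T(x,\g x)$, and define the \emph{critical exponent} of $H$ by
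\[ \delta=\delta(H)=\limsup_{r\to\infty}\frac1r\log\#\{\g\in H\mid d_\g\le r\}. \]
Let $Q$ be the bundle of unit area quadratic differentials over $\T$. The \emph{conical limit set} $\L_c(H)\subset\PMF$ consists of the vertical foliations of those geodesic rays which return to some compact subset of $Q/H$ at arbitrarily large times. The sphere $\PMF$ has dimension $h-1$, and its piecewise linear structure determines a metric up to bi-Lipschitz equivalence. We write $\dim$ for Hausdorff dimension in this metric. We say $H$ is \emph{non-elementary} if it contains two independent pseudo-Anosov elements.

For a non-elementary Kleinian group, the dimension of the conical limit set is the critical exponent, by Bishop and Jones \cite{bj}, following Patterson \cite{patterson} and Sullivan \cite{sullivan1}. The proofs use the fact that the action on the sphere is conformal. The action of $\G$ on $\PMF$ is only piecewise projective, and it contracts different directions at different rates. Nevertheless, for large subgroups the dimension depends on $\delta$ alone.

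\begin{theorem}\label{theorem:dimension}
Let $H$ be a non-elementary subgroup of $\G$. Then
\[ \frac{\delta}{2}\le\dim\L_c(H)\le\frac{h+\delta}{2}-1. \]
If $\delta>h-2$, then $H$ contains a pseudo-Anosov element whose axis lies in the principal stratum, and
\begin{equation}\label{eq:main}
\dim\L_c(H)=\frac{h+\delta}{2}-1.
\end{equation}
\end{theorem}

The right hand side of \eqref{eq:main} is $h-2+D$, where
\[ D=\frac{\delta-h+2}{2}\le1. \]
The next two results show that $D$ behaves like the critical exponent of a Fuchsian group. The group $SL(2,\R)$ acts on $Q$ preserving the Masur-Veech measure $\mu$, and its orbits project to Teichm\"uller discs. Let $r_\theta$ be rotation by $\theta$, and let $E(q)$ be the set of angles for which the vertical foliation of $r_\theta q$ lies in $\L_c(H)$.

\begin{theorem}\label{theorem:discs}
Let $H$ be a non-elementary subgroup of $\G$. If $D<0$, then $E(q)$ is empty for almost every $q$. If $D\ge0$, then the essential supremum of $\dim E(q)$ with respect to $\mu$ is $D$.
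\end{theorem}

Give the Teichm\"uller discs curvature $-1$. The Laplacian along the discs, i.e.\ the Casimir operator, is a non-negative self-adjoint operator $\Delta$ on the rotation invariant functions in $L^2(Q/H)$. Let $\l_0(H)$ be the bottom of its spectrum. For Fuchsian and Kleinian groups, the counterpart of the following formula is due to Elstrodt \cite{elstrodt}, Patterson \cite{patterson} and Sullivan \cite{sullivan2}.

\begin{theorem}\label{theorem:spectrum}
For every subgroup $H$ of $\G$,
\[ \l_0(H)=\begin{cases} D(1-D) & \text{if } \delta\ge h-1,\\ 1/4 & \text{if } \delta\le h-1.\end{cases} \]
In particular, if $H$ is non-elementary, then $\l_0(H)<1/4$ if and only if $\dim\L_c(H)>h-3/2$.
\end{theorem}

A non-elementary subgroup which virtually contains the stabilizer of a multicurve with $k$ components has $\delta>h-k$, see Proposition \ref{prop:examples}. So \eqref{eq:main} holds for all such subgroups with $k\le2$, for example the stabilizer of a primitive homology class on a closed surface. A lattice Veech group has $\delta=2$, and its limit set is a piecewise projective circle \cite{kl}. It therefore attains the lower bound in Theorem \ref{theorem:dimension}, and for $h=4$ it shows that \eqref{eq:main} can fail when $\delta=h-2$. We do not determine the dimension for $\delta\le h-2$, and we do not show that the threshold is optimal for $h>4$. Dowdall and Masur \cite{dm} showed that the non-pseudo-Anosov elements of $\G$ have growth exponent $h-1$, which is the threshold in Theorem \ref{theorem:spectrum}.

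Limit sets in $\PMF$ were introduced by Masur \cite{masur-handle} and McCarthy and Papadopoulos \cite{mp}; see Kent and Leininger \cite{kl} for a survey of the analogy with Kleinian groups. Their measure theory has been developed by Gekhtman \cite{gekhtman}, Coulon \cite{coulon}, Yang \cite{yang2} and Miyachi \cite{miyachi}, among others. Hausdorff dimension in the piecewise linear structure was studied for non-uniquely ergodic foliations by Masur \cite{masur-dim} and Chaika and Masur \cite{cm}, and our upper bound is a covering argument of the same kind as Masur's. We know of no earlier formula such as \eqref{eq:main} for subgroups.

The lower bound uses Rapaport's version \cite{rapaport} of the Ledrappier-Young formula, and a statement about linear maps, Proposition \ref{prop:linear}. This is closely related to the dimension formulas of B\'ar\'any, Hochman and Rapaport \cite{bhr} for self-affine sets in the plane, of Li, Pan and Xu \cite{lpx} in the projective plane, and of Li, Pan and Zhang \cite{lpz} for affine systems in $\R^d$. We have no control over the Zariski closure of the matrices which arise, so we give a direct proof.

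Section \ref{section:flow} fixes notation and proves the upper bounds. In Section \ref{section:semigroups} we find free semigroups in $H$ of almost full growth, and in Section \ref{section:limit sets} we show that they act linearly on pieces of the limit set. Section \ref{section:attractors} treats the linear problem. The three theorems are proved in Section \ref{section:proofs}.

\subsection{Outline}

The foliations whose rays pass near a lattice point at distance $t$ lie in a set of measure about $e^{-ht}$ and thickness about $e^{-2t}$. The thin direction is that of the horocycle flow. Whatever its shape in the other directions, such a set is covered by about $e^{(h-2)t}$ balls of radius $e^{-2t}$, and this gives the upper bounds. The same measure estimate, with a matching lower bound, gives the decay rate of matrix coefficients on $Q/H$, and hence Theorem \ref{theorem:spectrum}.

For the lower bound we pass to a semigroup in $H$ which acts linearly in period coordinates on some stratum. There are then two difficulties. The first is that the limit set might lie locally in a hyperplane, in which case its dimension would be at most $h-2$. We use the convexity of intersection numbers to show that the limit set of the semigroup embeds in a symplectic subquotient of the space of periods. The dimension of this subquotient is even, and is an upper bound for $\delta$, so it must be $h$ if $\delta>h-2$.

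The second difficulty is that the thin sets might be stacked so as to lose dimension. If $\delta>h-2$, then a natural measure on the limit set has non-atomic conditional measures along horocycles. We move a point a short way along one horocycle, and back along another, and show that this almost preserves the measure. It follows that the measure has full dimension $h-2$ transverse to the horocycles, and the remaining entropy contributes $D$. The comparison of two different pasts is in the spirit of the drift arguments of Benoist and Quint \cite{bq} and Eskin and Mirzakhani \cite{em}, and the passage from approximate translation invariance to entropy is in the spirit of Hochman \cite{hochman}.

\section{The geodesic flow and shadows}\label{section:flow}

In this section we collect some standard facts, and then prove the upper bounds in Theorems \ref{theorem:dimension} and \ref{theorem:discs}. We write $\lesssim$ and $\asymp$ for inequality and equality up to a multiplicative constant.

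Let $\MF$ be the space of measured foliations. The Thurston measure $\nu$ on $\MF$ is $\G$-invariant and homogeneous of degree $h$. Fix filling curves $\alpha_1,\dots,\alpha_l$ whose intersection numbers give a piecewise linear embedding of $\MF$ in $\R^l$, and let $|\cdot|$ be the $\ell^1$ norm, so $|\l|=\sum i(\l,\alpha_j)$. We identify $\PMF$ with $\{|\l|=1\}$, and write $[\l]=\l/|\l|$. Intersection numbers are Lipschitz \cite{rees,ls}, i.e.
\begin{equation}\label{eq:lipschitz}
|i(\l,\xi)-i(\l',\xi)|\lesssim|\l-\l'|\,|\xi|.
\end{equation}
For fixed $\xi$, the function $i(\cdot,\xi)$ is convex on the cone of weights of a birecurrent train track, see Mirzakhani \cite[Appendix A]{mirzakhani}, and also \cite[Appendix B]{arana}.

We write $q^+$ and $q^-$ for the vertical and horizontal foliations of a quadratic differential $q$, so its area is $i(q^+,q^-)$. A pair $\l,\xi$ \emph{fills} if $i(\l,\zeta)+i(\xi,\zeta)>0$ for all non-zero $\zeta\in\MF$. The map $q\mapsto(q^+,q^-)$ is a homeomorphism from the non-zero quadratic differentials onto the open set of filling pairs \cite{hm,gm}. The geodesic flow satisfies $(g_tq)^\pm=e^{\pm t}q^\pm$, and the Masur-Veech measure is
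\[ \mu(B)=(\nu\times\nu)\{(sq^+,sq^-)\mid q\in B,\ 0<s\le1\}. \]
Let $Q_r\subset Q$ be the set of differentials over the closed ball of radius $r$ about $x$. It is compact, so $|q^\pm|\asymp1$ on $Q_r$. As $|\l|^2$ is comparable to extremal length on $x$, we also have $|\g\l|\lesssim e^{d_\g}|\l|$.

If the ray $g_tq$ recurs to a compact subset of $Q/\G$, then $q^+$ is filling and uniquely ergodic, by Masur's criterion \cite{masur-dim}. In particular, it has positive intersection number with every foliation which is not a multiple of it. This applies to the attracting and repelling fixed points $f^\pm\in\PMF$ of a pseudo-Anosov element $f$. Recall that $f^k$ converges to $f^+$ uniformly on compact subsets of $\PMF\setminus f^-$.

We define the \emph{shadow} of $\g$ to be
\[ \Sh_C(\g)=\{\l\in\MF\mid |\g^{-1}\l|\le Ce^{-d_\g}\}. \]

\begin{lemma}\label{lemma:shadows}
The following hold with constants independent of $\g$.
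\begin{enumerate}[(i)]
\item If $q\in Q_r$ and $g_tq\in\g Q_r$ with $t\ge0$, then $|t-d_\g|\le2r$ and $q^+\in\Sh_C(\g)$, for some $C=C(r)$.
\item The $e^{-2d_\g}$-neighbourhood of $\Sh_C(\g)$ lies in $\Sh_{C'}(\g)$, for some $C'=C'(C)$.
\item Both $\nu(\Sh_C(\g))$ and $\mu\{q\in Q_r\mid q^+\in\Sh_C(\g)\}$ are $\lesssim e^{-hd_\g}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the triangle inequality, and from $|e^t\g^{-1}q^+|\asymp1$. For (ii), apply \eqref{eq:lipschitz} to $|\g^{-1}\l|=\sum i(\l,\g\alpha_j)$, using $|\g\alpha_j|\lesssim e^{d_\g}$. The first bound in (iii) holds as $\nu$ is invariant and homogeneous, and the second then follows from the definition of $\mu$.
\end{proof}

\begin{proposition}\label{prop:upper}
For any subgroup $H$ we have $\dim\L_c(H)\le h-2+D$. For almost every $q$, the set $E(q)$ is empty if $D<0$, and has dimension at most $D$ otherwise.
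\end{proposition}

\begin{proof}
By Lemma \ref{lemma:shadows}(i), each point of $\L_c(H)$ lies in $\Sh_C(\g)$ for infinitely many $\g\in H$, for some integer $C$. It suffices to treat each $C$ separately.

Choose a maximal $e^{-2d_\g}$-separated set in $\Sh_C(\g)\cap\PMF$, and consider the balls in $\PMF$ of radius $e^{-2d_\g}/2$ about its points. The cones joining these balls to the origin are disjoint, lie in $\Sh_{C'}(\g)$, and have measure $\gtrsim e^{-2(h-1)d_\g}$. So $\Sh_C(\g)\cap\PMF$ is covered by $\lesssim e^{(h-2)d_\g}$ balls of radius $e^{-2d_\g}$. The sum $\sum_{\g\in H} e^{(h-2-2s)d_\g}$ converges for $s>h-2+D$, which gives the first statement.

For $q\in Q_r$ the map $\theta\mapsto(r_\theta q)^+$ is uniformly Lipschitz, as the flat lengths of the $\alpha_j$ are bounded. Let $L_\g(q)$ be the measure of the set of $\theta$ with $(r_\theta q)^+\in\Sh_{C'}(\g)$. By Lemma \ref{lemma:shadows}(ii), the set of $\theta$ with $(r_\theta q)^+\in\Sh_C(\g)$ is covered by $\lesssim e^{2d_\g}L_\g(q)$ intervals of length $e^{-2d_\g}$. As $\mu$ and $Q_r$ are rotation invariant, $\int_{Q_r}L_\g\,d\mu\lesssim e^{-hd_\g}$. Therefore $\sum_{\g\in H} e^{(2-2s)d_\g}L_\g(q)$ is finite almost everywhere for $s>D$. This bounds the dimension of $E(q)$. If $D<0$ we may take $s=0$, and then only finitely many of the sets being covered are non-empty.
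\end{proof}

\section{Semigroups}\label{section:semigroups}

We now construct semigroups in a non-elementary subgroup $H$. Let $\L$ be the limit set of $H$, i.e.\ the closure of the set of fixed points of its pseudo-Anosov elements. It is perfect, and $H$ acts minimally on it \cite{mp}.

Fix a pseudo-Anosov element $f\in H$, and open neighbourhoods $U^\pm$ of $f^\pm$ in $\PMF$ such that every pair in $\Ub^+\times\Ub^-$ fills. For such a pair $i(\l,\xi)\asymp1$, and we write $q(\l,\xi)$ for the element of $Q$ with foliations $\l$ and $\xi/i(\l,\xi)$. These differentials form a compact set. Define the semigroup
\[ G=\{\g\in H\mid \g\Ub^+\subset U^+,\ \g^{-1}\Ub^-\subset U^-\}. \]
It contains all large powers of $f$, and it does not contain the identity, as $\PMF$ is connected. Replacing $f$ by $f^{-1}$ exchanges $U^+$ with $U^-$ and $G$ with $G^{-1}$, so each statement below has a symmetric version.

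\begin{lemma}\label{lemma:box}
The following hold for all $\g\in G$ and $\xi\in\Ub^-$, with uniform constants.
\begin{enumerate}[(i)]
\item For $\l\in\Ub^+$ we have $|\g\l|\asymp|\g^{-1}\xi|\asymp e^{d_\g}$.
\item For $\l\in\g\Ub^+$, the differential $g_{d_\g}q(\l,\xi)$ lies over a point a bounded distance from $\g x$.
\item The element $\g$ is pseudo-Anosov, and $\g^\pm\in U^\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\g\l|\asymp i(\g\l,\xi)=i(\l,\g^{-1}\xi)\asymp|\g^{-1}\xi|$, so all of these numbers are comparable to a single number $\rho$. As $\g$ preserves $\nu$ and $U^+$ is open, $\rho\gtrsim1$. If $e^t=|\g\l|$, then
\[ \g\, q(\l,[\g^{-1}\xi])=g_t\,q([\g\l],\xi). \]
Hence $|t|=d_\g+O(1)$, and as $t$ is bounded below, $t=d_\g+O(1)$. This gives (i) and (ii).

All positive powers of $\g$ lie in $G$, so $\g$ has infinite order. Suppose it preserves a multicurve $c$. Then $i(\g^k\l,c)$ and $i(\g^{-k}\xi,c)$ are constant, while $|\g^k\l|$ and $|\g^{-k}\xi|$ tend to infinity. In the limit we obtain a pair in $\Ub^+\times\Ub^-$ which does not fill, a contradiction. So $\g$ is pseudo-Anosov, and iterating it on $U^\pm$ locates its fixed points.
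\end{proof}

The next lemma is a version of Yang's extension lemma \cite{yang1}.

\begin{lemma}\label{lemma:extension}
There is a finite set $\Phi\subset H$ such that for every $\g\in H$ there are $\phi,\phi'\in\Phi$ with $\phi\g\phi'\in G$.
\end{lemma}

\begin{proof}
If not, there is a sequence $\g_k\in H$ such that for all $\phi,\phi'\in H$ we have $\phi\g_k\phi'\notin G$ for large $k$. We shall find a subsequence, elements $\phi,\phi'\in H$ and open neighbourhoods $V^\pm$ of $f^\pm$, such that $\phi\g_k\phi'V^+$ is disjoint from $V^-$ for large $k$. The north-south dynamics of $f$ then gives a $j$, independent of $k$, with $f^j\phi\g_k\phi'f^j\in G$, which is a contradiction.

If there is a constant subsequence, choose $\phi=1$, and $\phi'$ with $\g_k\phi'f^+\ne f^-$. Otherwise, pass to a subsequence along which $|\g_k\alpha|$ and $|\g_k^{-1}\alpha'|$ tend to infinity, for two of the curves $\alpha_j$, with $[\g_k\alpha]\to\zeta$ and $[\g_k^{-1}\alpha']\to\zeta'$. Choose $\phi,\phi'$ with $\phi^{-1}f^-\ne\zeta$ and $\phi'f^+\ne\zeta'$. If there are no suitable $V^\pm$, then along a further subsequence there are $\l_k\to\phi'f^+$ in $\PMF$ with $\xi_k=[\g_k\l_k]\to\phi^{-1}f^-$. Then
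\[ |\g_k\l_k|\ge i(\l_k,\g_k^{-1}\alpha')\to\infty\quad\text{and}\quad|\g_k^{-1}\xi_k|\ge i(\xi_k,\g_k\alpha)\to\infty. \]
This is impossible, as $|\g_k\l_k|\,|\g_k^{-1}\xi_k|=1$.
\end{proof}

We say a finite set $\A\subset G$ is \emph{separated} if the sets $\g\Ub^+$, for $\g\in\A$, are pairwise disjoint. A separated set freely generates a free semigroup. We write $R(\A)=\max_{\g\in\A}d_\g$.

\begin{lemma}\label{lemma:alphabet}
For all $0<s<\delta$ and $C\ge0$, there is a separated set $\A$ with $\log\#\A>s(R(\A)+C)$.
\end{lemma}

\begin{proof}
Choose $s<s'<\delta$. By Lemma \ref{lemma:extension} the growth exponent of $G$ is $\delta$, so for arbitrarily large $R$ at least $e^{s'R}$ elements of $G$ have $R-1\le d_\g\le R$. If $\g\Ub^+$ meets $\g'\Ub^+$ for two such elements, then $\g x$ and $\g'x$ are a bounded distance apart, by Lemma \ref{lemma:box}(ii). So each of these sets meets boundedly many others, and a definite proportion of them are pairwise disjoint.
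\end{proof}

\begin{lemma}\label{lemma:dense}
The points $\g^+$, for $\g\in G$, are dense in $\L\cap U^+$.
\end{lemma}

\begin{proof}
Let $f_1\in H$ be pseudo-Anosov with $f_1^+\in U^+$, and choose $\phi\in H$ with $\phi f^+\ne f_1^-$. If $\g_k=f_1^k\phi f^k$, then $\g_k\Ub^+$ converges to $f_1^+$, and $\g_k^{-1}\Ub^-$ converges to $f^-$. So $\g_k\in G$ for large $k$, and $\g_k^+\to f_1^+$.
\end{proof}

\section{Limit sets in period coordinates}\label{section:limit sets}

The aim of this section is to choose $f$ and $U^\pm$ so that $G$ acts linearly, Lemma \ref{lemma:linear}, and to show that its fixed points span a symplectic space of dimension $h$ when $\delta>h-2$, Proposition \ref{prop:span}.

Choose $f\in H$ so that a differential $q_0$ on its axis has as many distinct zeros away from the punctures as possible. Any differential close to $q_0$ has at least as many zeros, and if it has the same number, then it lies in the stratum of $q_0$.

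We recall the properties of period coordinates on this stratum, see \cite{ms,veech}. There is a real vector space $W$ with a skew form $\w$, possibly degenerate, such that the real and imaginary parts $(a,b)\in W\times W$ of the periods give a chart near $q_0$. The area is $\w(a,b)$, and $SL(2,\R)$ acts by linear combinations of $a$ and $b$. A mapping class acts locally between charts by $(a,b)\mapsto(Aa,Ab)$, where $A$ is a linear isomorphism preserving $\w$. We have $\dim W\le h$, with equality only for the principal stratum.

The differential $q_0$ has no vertical or horizontal saddle connections. A triangulation by saddle connections is therefore dual to two birecurrent train tracks, carrying $q_0^+$ and $q_0^-$, whose weights are the real and the imaginary periods. So there are open convex cones $C^\pm\subset W$, such that $(a,b)\in C^+\times C^-$ represents a differential in the stratum with foliations $F^+(a)$ and $F^-(b)$, where $F^\pm\colon C^\pm\to\MF$ are the train track embeddings \cite{ph}. These maps are piecewise linear, and
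\begin{equation}\label{eq:bilinear}
i(F^+(a),F^-(b))=\w(a,b)>0.
\end{equation}

Choose $U^\pm$ so small that for $(\l,\xi)\in\Ub^+\times\Ub^-$, the differential $q(\l,\xi)$ either has more zeros than $q_0$, or lies in $C^+\times C^-$. As the $F^\pm$ are embeddings, we may also arrange that
\[ O^\pm=\{a\in C^\pm\mid [F^\pm(a)]\in U^\pm\} \]
are convex cones, whose closures $\Ob^\pm$ in $W\setminus0$ lie in $C^\pm$. We say a linear isomorphism $A$ of $W$ is \emph{positive} if it preserves $\w$, and $A\Ob^+\subset O^+$ and $A^{-1}\Ob^-\subset O^-$.

\begin{lemma}\label{lemma:linear}
For each $\g\in G$ there is a unique positive map $A_\g$ such that
\[ \g F^+(a)=F^+(A_\g a)\quad\text{and}\quad\g^{-1}F^-(b)=F^-(A_\g^{-1}b) \]
for all $a\in\Ob^+$ and $b\in\Ob^-$. Furthermore, $\|A_\g\|\asymp\|A_\g^{-1}\|\asymp e^{d_\g}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:box}(iii) and the choice of $f$, the axis of $\g$ lies in the chart, so $\g^+=[F^+(a_\g)]$ and $\g^-=[F^-(b_\g)]$ for some $a_\g\in O^+$ and $b_\g\in O^-$. Let $a\in\Ob^+$. The image of $(a,b_\g)$ under $\g$ has the same number of zeros as $q_0$, and its projective foliations lie in $U^+\times U^-$. So $\g F^+(a)=F^+(a')$ for some $a'\in O^+$. In the same way $\g^{-1}F^-(b)=F^-(b')$ for some $b'\in O^-$.

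Now $\g$ sends the differential $(a,b')$ to $(a',b)$, so locally $a'=Aa$ and $b=Ab'$. The map $A$ is a locally constant function of $(a,b)$, and hence constant on $O^+\times O^-$. Uniqueness holds as $O^+$ is open, and the norm estimates follow from Lemma \ref{lemma:box}(i).
\end{proof}

By uniqueness, $A_{\g\g'}=A_\g A_{\g'}$. A positive map $A$ strictly contracts the Hilbert metric on $\P O^+$, as does $A^{-1}$ on $\P O^-$. So they have attracting eigenvectors $a\in O^+$ and $b\in O^-$ respectively, and $A^kz$ converges projectively to $a$ whenever $\w(z,b)\ne0$. For $A_\g$ these eigenvectors are $a_\g$ and $b_\g$. As $\w>0$ on $O^+\times O^-$, we obtain the following.

\begin{lemma}\label{lemma:subspace}
Let $A_j$ be a family of positive maps, with eigenvectors $a_j$ and $b_j$ as above. If a subspace is invariant under some power of each $A_j$, and is not $\w$-orthogonal to all of the $b_j$, then it contains all of the $a_j$. \qed
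\end{lemma}

A finite family of positive maps has \emph{attractors} $X\subset\P O^+$ and $Y\subset\P O^-$, which are the non-empty compact sets with $X=\bigcup A_jX$ and $Y=\bigcup A_j^{-1}Y$.

\begin{lemma}\label{lemma:attractor}
Let $X$ and $Y$ be the attractors for a separated set $\A\subset G$. Then $F^+$ is a bi-Lipschitz embedding of $X$ in $\L\cap\L_c(H)$, and the foliations in $F^+(X)$ and $F^-(Y)$ are filling and uniquely ergodic. Furthermore, $\dim X\ge(\log\#\A)/(2R(\A))$.
\end{lemma}

\begin{proof}
A piecewise linear embedding is bi-Lipschitz on compact sets. A point $\l\in F^+(X)$ lies in $w_k\Ub^+$ for all initial segments $w_k$ of some infinite word in $\A$. It is the limit of the points $w_kf^+\in\L$, and it is conical by Lemma \ref{lemma:box}(ii). Masur's criterion applies to $\l$, and by symmetry to the points of $F^-(Y)$.

If $w$ is a word of length $k$, then $A_w^{-1}$ acts on $\P W$ with Lipschitz constant $\lesssim\|A_w\|\,\|A_w^{-1}\|\lesssim e^{2kR(\A)}$. So the sets $A_wX$, for distinct words of length $k$, are at least $ce^{-2kR(\A)}$ apart, for some $c>0$. The mass distribution principle gives the last statement.
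\end{proof}

\begin{proposition}\label{prop:span}
If $\delta>h-2$, then $\dim W=h$ and $\w$ is non-degenerate. Furthermore, the vectors $a_\g$, for $\g\in G$, span $W$, and so do the vectors $b_\g$.
\end{proposition}

\begin{proof}
Let $P^+$ be the span of the $a_\g$, and let $P^-$ be the span of the $b_\g$. By Lemma \ref{lemma:dense}, every point of $\L\cap U^\pm$ is represented by a vector in $P^\pm\cap O^\pm$. As $\L$ is invariant, both subspaces are preserved by every $A_\g$. Let $Z=P^++P^-$, and let $Z_0$ be the kernel of the restriction of $\w$ to $Z$. Then $Z/Z_0$ is symplectic, so its dimension $\rho$ is even, and each $A_\g$ acts on it with determinant one. Let $X$ and $Y$ be the attractors for a separated set $\A$.

\begin{claim}
The projection from $X$ to $\P(Z/Z_0)$ is injective.
\end{claim}

\begin{proof}
Suppose $a$ and $a+u$ are vectors in $O^+$ representing distinct points of $X$, with $u\in Z_0$. Let $\l=F^+(a)$ and $\l'=F^+(a+u)$, so $i(\l,\l')>0$ by Lemma \ref{lemma:attractor}. Let $w_k$ be the word of length $k$ with $a\in A_{w_k}O^+$, and let $\xi_k=w_k^{-1}\l'$.

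We first show that $[\xi_k]\in U^-$ for large $k$. By Lemma \ref{lemma:box}(i), $|w_k^{-1}\l|\to0$. As $i(w_k^{-1}\l,\xi_k)$ is a positive constant, $|\xi_k|\to\infty$. Now let $\xi$ be a foliation in $F^-(Y)$. Then $[w_k^{-1}\xi]\in F^-(Y)$ and $|w_k^{-1}\xi|\to\infty$, while $i(w_k^{-1}\xi,\xi_k)$ is constant. So every limit point of $[\xi_k]$ has zero intersection number with a point of $F^-(Y)$, and is therefore equal to it. As $F^-(Y)\subset U^-$, this proves the assertion.

Fix such a $k$. As $[\xi_k]\in\L$, we have $\xi_k=F^-(b)$ with $b\in P^-\cap O^-$. For small $t$ the vector $A_{w_k}^{-1}(a+tu)$ lies in $O^+$, so \eqref{eq:bilinear} gives
\[ i(F^+(a+tu),\l')=\w(A_{w_k}^{-1}(a+tu),b). \]
The right hand side does not depend on $t$, as $A_{w_k}^{-1}u\in Z_0$. So the left hand side is a convex function of $t\in[0,1]$, which is a positive constant near $t=0$, and vanishes at $t=1$. This is a contradiction.
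\end{proof}

We now show that $\delta\le\rho$. Fix $b_0\in P^-\cap O^-$, and work in the affine chart $\w(\cdot,b_0)=1$ of $\P(Z/Z_0)$. The image $O$ of $Z\cap O^+$ is a bounded open set in this chart. Let $\Omega$ be the union of the sets $A_wO$ over all words of some large length. Then $\Omega$ lies in a small neighbourhood of the image of $X$, so by the claim the sets $A_\g\Omega\subset\Omega$, for $\g\in\A$, are disjoint. The Jacobian of $A_\g$ at $a\in O$ is $\w(A_\g a,b_0)^{-\rho}\asymp e^{-\rho d_\g}$. Comparing volumes gives $\#\A\lesssim e^{\rho R(\A)}$, with a constant independent of $\A$. By Lemma \ref{lemma:alphabet}, $\delta\le\rho$.

Both $\rho$ and $h$ are even, and $h-2<\delta\le\rho\le\dim W\le h$. So $\rho=h$, and $W=P^++P^-$ is symplectic. Suppose $P^+\ne W$. Its orthogonal complement is then a non-zero invariant subspace, which is not orthogonal to $P^-$. By Lemma \ref{lemma:subspace} it contains $P^+$, so $\dim P^+\le h/2$. Every attractor $X$ then has dimension at most $h/2-1$, and Lemmas \ref{lemma:alphabet} and \ref{lemma:attractor} give $\delta\le h-2$, a contradiction. So $P^+=W$, and by symmetry $P^-=W$.
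\end{proof}

\section{Attractors}\label{section:attractors}

In this section $W$ is symplectic of dimension $h$, and $A_1,\dots,A_N$ are positive maps such that the cones $A_j\Ob^+$ are pairwise disjoint. We assume that the eigenvectors $a_j$ span $W$, and that the eigenvectors $b_j$ span $W$. Let $\chi$ be the top Lyapunov exponent for independent uniform choices of the $A_j$. We shall prove the following estimate for the attractor $X$.

\begin{proposition}\label{prop:linear}
If $\log N>(h-2)\chi$, then $\dim X\ge\dfrac h2-1+\dfrac{\log N}{2\chi}$.
\end{proposition}

Let $m$ and $m^-$ be the probability measures with $m=\frac1N\sum(A_j)_*m$ and $m^-=\frac1N\sum(A_j^{-1})_*m^-$. Their supports are $X$ and $Y$. For $y\in Y$, let $\pi_y\colon\P O^+\to\P(W/y)$ be the projection from $y$, and let $m_{y,p}$ be the conditional measure of $m$ on the line through $y$ and $p$. We may choose it to be a measurable function of $(y,p)$.

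The semigroup generated by the $A_j$ is proximal, and it is strongly irreducible by Lemma \ref{lemma:subspace}. Let $\chi=\chi_0>\dots>\chi_k=-\chi$ be the distinct Lyapunov exponents, with multiplicities $n_j$. The spectrum is symmetric, $n_0=n_k=1$, and the Oseledets line with exponent $-\chi$ has distribution $m^-$. The disjointness of the cones means that a point of $X$ determines its coding. In this situation Rapaport's formulas for a Furstenberg measure, and for its projections and slices, give the following.

\begin{theorem}[Rapaport \cite{rapaport}]\label{theorem:ly}
There are numbers $0\le\beta_j\le n_j$, for $1\le j\le k$, with
\[ \log N=\sum_{j=1}^k\beta_j(\chi-\chi_j), \]
such that $m$ is exact dimensional of dimension $\beta_1+\dots+\beta_k$. For $m^-\times m$ almost every $(y,p)$, the measures $(\pi_y)_*m$ and $m_{y,p}$ are exact dimensional, of dimensions $\beta_1+\dots+\beta_{k-1}$ and $\beta_k$ respectively.
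\end{theorem}

From now on we assume that $\log N>(h-2)\chi$. By symmetry of the spectrum, $\sum_{0<j<k}n_j(\chi-\chi_j)=(h-2)\chi$. Therefore
\begin{equation}\label{eq:slice}
\beta_k\ge\frac{\log N-(h-2)\chi}{2\chi}>0.
\end{equation}
In particular, almost every $m_{y,p}$ is non-atomic. We will use this to show that the projections have dimension $h-2$.

Fix $b_0\in O^-$, and identify $\P\Ob^+$ with a compact convex set $K$ in the affine hyperplane $\mathbb A=\{\w(\cdot,b_0)=1\}$. For a word $w$, with product $A_w$, we write $wp=A_wp/\w(A_wp,b_0)$. Uniformly in $p\in K$,
\[ |A_wp|\asymp\w(A_wp,b_0)=\w(p,A_w^{-1}b_0)\asymp|A_w^{-1}b_0|, \]
so all of these are comparable to $\|A_w\|$. It follows that the maps $w\colon K\to K$ are uniformly Lipschitz, and that $\|A_{ww'}\|\asymp\|A_w\|\,\|A_{w'}\|$. As the length of $w$ tends to infinity, the diameters of $wK$ and $w^{-1}Y$ tend to zero, and so $\|A_w\|\to\infty$.

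For $y\in Y$, represented by a vector in $O^-$, define the vector field
\[ e_y(p)=\frac{y-\w(y,b_0)p}{\w(p,y)} \]
on $K$. It is tangent to the lines through $y$, and $\w(p,e_y(p))=1$. So if $p,p'\in K$ are collinear with $y$, then
\begin{equation}\label{eq:collinear}
p'-p=\w(p,p')\,e_y(p).
\end{equation}

We say a function $\psi$ is \emph{$\s$-smooth} if $|\psi|$, $\s|\nabla\psi|$ and $\s^2|\nabla^2\psi|$ are at most one. We say a smooth vector field $v$, defined near $X$, is \emph{flat} if
\[ \sup_\psi\ \s\left|\int\partial_v\psi\,dm\right|\to0,\text{ as }\s\to0, \]
where the supremum is over $\s$-smooth functions on $\mathbb A$. By the product rule, a linear combination of flat vector fields with smooth coefficients is flat.

\begin{lemma}\label{lemma:flat}
For all $y_0,y_0'\in Y$, the vector field $e_{y_0}-e_{y_0'}$ is flat.
\end{lemma}

\begin{proof}
Let $y$ and $y'$ be independent random points, distributed as $m^-$ conditioned on small neighbourhoods of $y_0$ and $y_0'$, and let $v=e_y-e_{y'}$. Shrinking the neighbourhoods makes $v$ uniformly close to $e_{y_0}-e_{y_0'}$. So it suffices to show, for fixed neighbourhoods, that $\s\,\E\int\partial_v\psi\,dm\to0$ uniformly in $\psi$. Constants below may depend on the neighbourhoods.

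Fix $L\ge1$ and $0<\eta<1$. Choose letters uniformly and independently at random, stopping at the first word $w$ with $\|A_w\|^2\ge L/\s$. Then $\|A_w\|^2\asymp L/\s$. Let $z=w^{-1}y$ and $z'=w^{-1}y'$, and write $\mathcal W$ for the Wasserstein distance between probability measures on $X$.

\begin{claim}\label{claim:stopping}
The distributions of $z$ and $z'$ are at most a constant multiple of $m^-$, and
\[ \e(\s)=\E\int\mathcal W(m_{z,p},m_{z',p})\,dm(p)\to0,\text{ as }\s\to0. \]
\end{claim}

\begin{proof}
For the first statement we may assume that $y$ has distribution $m^-$. Let $j_1,j_2,\dots$ be random letters, so that $\zeta=\lim A_{j_1}^{-1}\cdots A_{j_l}^{-1}b_0$ has distribution $m^-$. Summing over the possible lengths of $w$, we see that the probability that $z$ lies in a set $B$ is at most
\[ \E\left(1_B(\zeta)\cdot\#\{l\mid L/\s\le\|A_{j_l}\cdots A_{j_1}\|^2\le CL/\s\}\right). \]
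The number of such $l$ is uniformly bounded, as the norm is multiplicative up to a constant, and tends to infinity with the length. This gives the first statement.

The map $z\mapsto(p\mapsto m_{z,p})$ is measurable, with values in a separable metric space, whose metric is the integral in the claim. By Lusin's theorem it is uniformly continuous on a compact set of $m^-$-measure close to one. By the first statement, $z$ and $z'$ lie in this set with probability close to one, uniformly in $\s$. The distance between them tends to zero with $\s$, and $\mathcal W$ is bounded, so $\e(\s)\to0$.
\end{proof}

Let $M_z$ be the distribution of a pair $(p,p')$, where $p$ is chosen according to $m$, and then $p'$ according to $m_{z,p}$. This distribution is symmetric. Given $w$, $y$ and $y'$, we choose four random points of $X$, as follows.
\begin{itemize}
\item Choose $(p_1,p_2)$ according to $M_z$.
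\item Given $p_2$, the point $p_1$ has distribution $m_{z,p_2}$. Couple it optimally to a point $p_3$ with distribution $m_{z',p_2}$. Then $(p_2,p_3)$ has distribution $M_{z'}$.
\item Given $p_3$, the point $p_2$ has distribution $m_{z',p_3}$. Couple it optimally to a point $p_4$ with distribution $m_{z,p_3}$.
\end{itemize}
The pairs $(p_1,p_2)$ and $(p_3,p_4)$ have the same conditional distribution $M_z$. If $J=|p_1-p_3|+|p_2-p_4|$, then $\E J=2\e(\s)$. Let $x_i=wp_i$. By the self-similarity of $m$, the point $x_1$ has distribution $m$, and is independent of $(y,y')$.

As $A_w$ is symplectic,
\[ \Theta(p,p')=\frac L\s\,\w(wp,wp')=\frac L\s\cdot\frac{\w(p,p')}{\w(A_wp,b_0)\,\w(A_wp',b_0)} \]
is uniformly bounded and Lipschitz on $K\times K$, and $|\Theta(p,p')|\asymp|\w(p,p')|$. Write $\theta=\Theta(p_1,p_2)$. The points $x_1,x_2$ are collinear with $y$, and $x_3,x_2$ are collinear with $y'$. So \eqref{eq:collinear} gives
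\[ x_3-x_1=\frac\s L\left(\theta\,e_y(x_1)-\Theta(p_3,p_2)\,e_{y'}(x_3)\right)=\frac\s L\left(\theta\,v(x_1)+O(J)\right). \]
Let $\varphi(t)=t/(t^2+\eta^2)$, so $|\varphi|\le1/\eta$ and $|\varphi'|\le1/\eta^2$. If $\psi$ is $\s$-smooth, then by Taylor's theorem,
\[ \psi(x_3)\,\varphi(\Theta(p_3,p_4))-\psi(x_1)\,\varphi(\theta)=\frac{\theta\varphi(\theta)}{L}\,\s\partial_v\psi(x_1)+O\left(\frac1{L^2\eta}+\frac{J}{\eta^2}\right). \]
The left hand side has expectation zero. Multiplying by $L$, we obtain
\[ \s\left|\E\int\partial_v\psi\,dm\right|\lesssim\E\,\frac{\eta^2}{\theta^2+\eta^2}+\frac1{L\eta}+\frac{L\,\e(\s)}{\eta^2}. \]
By Claim \ref{claim:stopping}, the first term on the right is at most a constant times
\[ \iint\frac{\eta^2}{\w(p,p')^2+\eta^2}\,dM_z(p,p')\,dm^-(z), \]
which does not depend on $\s$ or $L$. The conditional measures are non-atomic, so $p\ne p'$ almost surely, and then $\w(p,p')\ne0$ by \eqref{eq:collinear}. Hence this integral tends to zero with $\eta$. The lemma follows by letting $\s\to0$, then $L\to\infty$, and finally $\eta\to0$.
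\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Choose $y\in Y$ for which Theorem \ref{theorem:ly} holds. As $Y$ spans $W$, the vectors $e_{y_0}(p)$, for $y_0\in Y$, span the tangent space of $\mathbb A$. Their differences therefore span the hyperplane in it defined by $\w(p,\cdot)=0$. By Lemma \ref{lemma:flat} and a partition of unity, every smooth vector field tangent to these hyperplanes is flat.

Let $d=h-2$, and regard $\pi_y$ as a map to the affine space $\{\w(\cdot,y)=1\}/y\cong\R^d$. Its fibres are transverse to the hyperplanes, so every constant vector field $u$ on $\R^d$ lifts to a flat vector field. Hence $\bar m=(\pi_y)_*m$ satisfies $\s\int\partial_u\psi\,d\bar m\to0$, uniformly over $\s$-smooth functions on $\R^d$. Applying this to the translates of $\psi$, and integrating, gives
\[ \int\left(\psi(p-\s u)-\psi(p)\right)d\bar m(p)\to0. \]
By smoothing, the same holds uniformly over functions with $|\psi|\le1$ and Lipschitz constant $O(1/\s)$. Define the probability density
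\[ f_\s(p)=\s^{-d}\,\bar m(p+[0,\s)^d). \]
Taking $\psi(p)$ to be the average over $p-[0,\s)^d$ of an arbitrary function bounded by one, we obtain
\begin{equation}\label{eq:translate}
\|f_\s(\cdot+\s u)-f_\s\|_{L^1}\to0,\text{ as }\s\to0.
\end{equation}

Let $S(\s)$ be the entropy of $\bar m$ with respect to a grid of cubes of side $\s$, averaged over translates of the grid. Then $S(\s)-S(2\s)$ is the integral, against $f_{2\s}(p)\,dp$, of the entropy of the probability vector
\[ \left(\frac{f_\s(p+\s u)}{2^df_{2\s}(p)}\right)_{u\in\{0,1\}^d}. \]
By \eqref{eq:translate}, the mean distance from this vector to the uniform vector tends to zero. So $S(\s)-S(2\s)\to d\log2$, and $S(\s)/\log(1/\s)\to d$. Translating the grid changes the entropy by a bounded amount, so $\bar m$ has entropy dimension $d$. For an exact dimensional measure this is equal to the dimension \cite{young}. Therefore $\dim X\ge\dim m=h-2+\beta_k$, and the result follows from \eqref{eq:slice}.
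\end{proof}

\section{Dimension and spectrum}\label{section:proofs}

We now prove the three theorems, and then give some examples.

\begin{proof}[Proof of Theorem \ref{theorem:dimension}]
The upper bound is Proposition \ref{prop:upper}, and the lower bound $\delta/2$ follows from Lemmas \ref{lemma:alphabet} and \ref{lemma:attractor}. Suppose $\delta>h-2$, and choose $f$ and $G$ as in Section \ref{section:limit sets}. By Proposition \ref{prop:span}, $\dim W=h$, so the axis of $f$ lies in the principal stratum.

By the same proposition, there are $\phi_1,\dots,\phi_h$ and $\phi_1',\dots,\phi_h'$ in $G$ such that the $a_{\phi_j}$ form a basis of $W$, and so do the $b_{\phi_j'}$. As $\L$ is perfect, there is a $\phi_0\in G$ whose attracting point differs from those of $\phi_1,\dots,\phi_h$. For large $l$, put $\g_0=\phi_0^l$ and $\g_j=\phi_j^l(\phi_j')^l$. The set $\g_j\Ub^+$ is close to $\phi_j^+$, and for $j\ge1$ the set $\g_j^{-1}\Ub^-$ is close to $(\phi_j')^-$. So $\{\g_0,\dots,\g_h\}$ is separated, and both $a_{\g_1},\dots,a_{\g_h}$ and $b_{\g_1},\dots,b_{\g_h}$ are bases.

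If $\A$ is separated, then so is
\[ \A'=\{\g_1,\dots,\g_h\}\cup\g_0\A, \]
and $R(\A')\le R(\A)+C$, where $C$ does not depend on $\A$. Given $h-2<s<\delta$, we may choose $\A$ with $\log\#\A'>sR(\A')$, by Lemma \ref{lemma:alphabet}. The maps $A_\g$, for $\g\in\A'$, satisfy the assumptions of Section \ref{section:attractors}, and $\chi\le R(\A')$, by Lemma \ref{lemma:linear} and the triangle inequality. By Proposition \ref{prop:linear}, their attractor satisfies
\begin{equation}\label{eq:large}
\dim X>\frac{h+s}2-1.
\end{equation}
By Lemma \ref{lemma:attractor}, $\L_c(H)$ contains a bi-Lipschitz copy of $X$. Letting $s$ tend to $\delta$ gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:discs}]
By Proposition \ref{prop:upper}, it remains to show that if $0<s<D$, then $\dim E(q)\ge s$ on a set which is not null. By \eqref{eq:large} there is an attractor $X\subset\mathbb A\cong\R^{h-1}$ with $\dim X>h-2+s$. By the Marstrand-Mattila slicing theorem \cite[Theorem 10.10]{mattila}, in almost every direction a set of lines of positive measure meets $X$ in dimension at least $s$. The vector $b_0\in O^-$ is parallel to $\mathbb A$, and we apply this to directions close to $b_0$. We obtain a non-null set of planes in $W$ which meet both $O^+$ and $O^-$, and whose projectivizations meet $X$ in dimension at least $s$.

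The pairs $(a,b)\in O^+\times O^-$ spanning such planes form a non-null set. On the principal stratum $\mu$ is in the Lebesgue measure class, so after rescaling to unit area they give a non-null set of $q\in Q$. The points of $X$ in the plane of $q=(a,b)$ are represented by vectors $a+tb\in O^+$. As $O^+$ is convex, the differential $(a+tb,b)$ lies on the horocycle through $q$. Its vertical foliation $F^+(a+tb)$ is therefore a multiple of $(r_\theta q)^+$, with $\tan\theta=-t$. Hence $\dim E(q)\ge s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:spectrum}]
Let $F\in L^2(Q/H)$ be non-zero and rotation invariant. The matrix coefficient $\langle g_tF,F\rangle$ is the integral of the spherical function $\Psi_\kappa(t)$ against the spectral measure of $F$ for $\Delta$. Here $\Psi_\kappa(t)$ is the normalized radial eigenfunction on the hyperbolic plane with eigenvalue $\kappa$, evaluated at distance $2t$. If $\kappa=s(1-s)$ with $1/2\le s\le1$, then
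\[ e^{(2s-2)t}\lesssim\Psi_\kappa(t)\lesssim(1+t)e^{(2s-2)t}, \]
and $|\Psi_\kappa|\le\Psi_{1/4}$ for $\kappa\ge1/4$. Define $s(F)\in[1/2,1]$ by letting $s(F)(1-s(F))$ be the smaller of $1/4$ and the bottom of the support of the spectral measure. Then
\begin{equation}\label{eq:decay}
2s(F)-2=\max\left\{-1,\ \limsup_{t\to\infty}\frac1t\log|\langle g_tF,F\rangle|\right\}.
\end{equation}
Let $F_r=\sum_{\g\in H}1_{\g Q_r}$. By unfolding,
\[ \langle g_tF_r,F_r\rangle\asymp\sum_{\g\in H}\mu(Q_r\cap g_{-t}\g Q_r). \]
By Lemma \ref{lemma:shadows}, each term is $\lesssim e^{-ht}$, and vanishes unless $|t-d_\g|\le2r$.

\begin{claim}
If $r$ is large enough, then $\mu(Q_r\cap g_{-t}\g Q_r)\gtrsim e^{-ht}$ whenever $|t-d_\g|\le1$.
\end{claim}

\begin{proof}
We apply Section \ref{section:semigroups} to the whole group $\G$. Choose $\phi,\phi'\in\Phi$ with $\g'=\phi\g\phi'\in G$, and let
\[ B=\{g_sq(\l,\xi)\mid\l\in\g'U^+,\ \xi\in U^-,\ 0\le s\le1\}. \]
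By Lemma \ref{lemma:box}(i) and the invariance of $\nu$, the cone joining $\g'U^+\subset\PMF$ to the origin has measure $\asymp e^{-hd_{\g'}}$. So $\mu(B)\asymp e^{-ht}$. By Lemma \ref{lemma:box}(ii), $\phi^{-1}B\subset Q_r\cap g_{-t}\g Q_r$, for some $r$ independent of $\g$.
\end{proof}

It follows that for large $r$ the right hand side of \eqref{eq:decay} for $F_r$ is $\max\{-1,\delta-h\}$, i.e.\ $s(F_r)=\max\{1/2,D\}$. A bounded function $F$ with compact support is dominated by a multiple of some $F_r$, so $s(F)\le\max\{1/2,D\}$. Such functions are dense, so $\min\{\l_0(H),1/4\}$ has the value stated in the theorem.

It remains to check that $\l_0(H)\le1/4$. The number $\langle e^{-\tau\Delta}F_r,F_r\rangle$ is the integral over $SL(2,\R)$ of the matrix coefficient of $F_r$ against the hyperbolic heat kernel. The matrix coefficient is non-negative, and bounded below near the identity, where the heat kernel is comparable to $\tau^{-3/2}e^{-\tau/4}$ for large $\tau$. So $e^{-\tau\l_0(H)}\gtrsim\tau^{-3/2}e^{-\tau/4}$, as required. The final statement follows from Theorem \ref{theorem:dimension}.
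\end{proof}

Finally, we justify the examples in the introduction, using the divergence argument of Dal'Bo, Otal and Peign\'e \cite{dop}.

\begin{proposition}\label{prop:examples}
Let $H$ be a non-elementary subgroup which contains a finite index subgroup $H_0$ of the stabilizer of a multicurve $c$ with $k\ge1$ components. Then $\delta(H)>h-k$.
\end{proposition}

\begin{proof}
By Minsky's theorem \cite{minsky}, the region of $\T$ where $c$ is short is, up to additive error, the product of $\T(\Sigma\setminus c)$ and $k$ horoballs, with the supremum metric. A ball of radius $r$ contains $\gtrsim e^{(h-2k)r}$ lattice points in the first factor \cite{abem}, and $\gtrsim e^r$ twists in each horoball, as in \cite{dm}. So $\sum_{\g\in H_0}e^{-(h-k)d_\g}$ diverges. By Lemma \ref{lemma:extension}, the same series diverges over $G_0=G\cap\phi H_0\phi'$, for some $\phi,\phi'\in H$.

Every $\g\in G_0$ sends $c''=(\phi')^{-1}c$ to $c'=\phi c$. Suppose $\g,\g'\in G_0$ and $\l\in\g\Ub^+\cap\g'\Ub^+$, and let $\xi\in U^-$. By Lemma \ref{lemma:box}(i), $i(c',\l)=i(c'',(\g')^{-1}\l)\lesssim e^{-d_{\g'}}$. Pairs in $\Ub^+\times\Ub^-$ fill, so
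\[ 1\lesssim i(c'',[\g^{-1}\l])+i(c'',[\g^{-1}\xi])\lesssim e^{d_\g-d_{\g'}}+e^{-d_\g}. \]
After discarding finitely many elements of $G_0$, this inequality, together with the one obtained by exchanging $\g$ and $\g'$, bounds $|d_\g-d_{\g'}|$. By Lemma \ref{lemma:box}(ii), each set $\g\Ub^+$ then meets boundedly many others, so $G_0$ is a finite union of families in which these sets are disjoint. Hence there is a finite separated set $\A$ with $\sum_{\g\in\A}e^{-sd_\g}>1$ for $s=h-k$, and so also for some $s>h-k$. As $\A$ generates a free semigroup, the triangle inequality shows that $\sum_{\g\in H}e^{-sd_\g}$ diverges, so $\delta(H)\ge s$.
\end{proof}

\end{document}
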